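\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title{Asymptotic self-similarity of global solutions to the semilinear Euler-Poisson-Darboux-Tricomi equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the global solutions of the semilinear Euler-Poisson-Darboux-Tricomi equation with nonlinearity $|u|^p$ and compactly supported data of finite energy, without any assumption of smallness, sign or symmetry. The power $p$ is energy-subcritical and lies above a conformal exponent and a shifted Fujita exponent. Under one further condition on the coefficients, every global solution either decays at almost the linear rate or converges, after rescaling, to a single positive self-similar solution. For strong damping this covers all energy-subcritical powers above the blow-up range. For the classical wave equation it covers $\frac{n+3}{n-1}<p<\frac{n+2}{n-2}$. The proof rests on a damped equation on hyperbolic space and on a one-sided \L ojasiewicz inequality that remains valid near sums of diverging profiles.
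\end{abstract}

\begin{flushleft}
\textbf{Keywords} large data, self-similar solution, soliton resolution, \L ojasiewicz inequality, Tricomi equation, Euler-Poisson-Darboux equation

\textbf{AMS Classification (2020)} 35B40, 35B33, 35C06, 35L71, 35Q05.
\end{flushleft}

\section{Introduction}

This paper deals with the Cauchy problem
\begin{equation}\label{EPDT}
\begin{cases}\partial_t^2u-t^{2\ell}\Delta u+\mu t^{-1}\partial_tu+\nu^2t^{-2}u=|u|^p,& x\in\R^n,\ t>1,\\
u(1,x)=u_0(x),\quad \partial_tu(1,x)=u_1(x), & x\in \R^n,\end{cases}
\end{equation}
for the \emph{semilinear Euler-Poisson-Darboux-Tricomi equation}. Throughout, $n\geqslant1$, $p>1$, $\ell>-1$, $\mu,\nu^2\geqslant0$ and $\delta\doteq(\mu-1)^2-4\nu^2\geqslant0$. The data have compact support and may be large. The choice $\ell=\mu=\nu=0$ gives the classical equation $\Box u=|u|^p$.

The problem is governed by the numbers
\[
\alpha_1\doteq\frac{(n-1)(\ell+1)+\mu+\ell}{2},\qquad \alpha_2\doteq(\ell+1)n+\frac{\mu-1-\sqrt\delta}{2},\qquad \alpha_*\doteq\min\{\alpha_1,\alpha_2\}.
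\]
The first two are the natural decay rates of linear solutions near the light cone and in its interior. Let $p_{\mathrm{Fuj}}\doteq1+2/\alpha_2$, and let $p_{\mathrm{Str}}$ be the larger root of $\alpha_1p(p-1)=(1-\ell)p+\ell+1$. Palmieri \cite{Pal} proved that suitable arbitrarily small data lead to blow-up when $p<\max\{p_{\mathrm{Str}},p_{\mathrm{Fuj}}\}$ or $p=p_{\mathrm{Fuj}}$. Lai, Palmieri and Takamura \cite{LPT} settled the case $p=p_{\mathrm{Str}}$. Above these exponents, small solutions are known to be global in many cases; see \cite{DAb,GLS,HWY} and the recent papers \cite{HLY,LG,LY}.

These results concern small amplitudes. They do not say what a general global solution looks like, nor what lies between decay and blow-up. For the heat equation $u_t-\Delta u=u^p$ with $1+\frac2n<p<\frac{n+2}{n-2}$, this was understood by Kavian \cite{Kav} and Kawanago \cite{Kaw}. Linear decay is separated from blow-up by solutions that decay at the rate of the self-similar solution of Haraux and Weissler \cite{HW}. For hyperbolic equations, usually with the nonlinearity $|u|^{p-1}u$, the closest results are the following:
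\begin{itemize}
\item for the energy-critical wave equation, resolution into solitons in the radial case \cite{DKM} and, without symmetry, along a sequence of times \cite{DJKM};
\item for energy-subcritical powers, scattering of radial solutions that stay bounded in the critical Sobolev space \cite{Shen};
\item the study of self-similar solutions in \cite{KW} and, for the cubic equation in $\R^3$, numerical evidence for a self-similar threshold \cite{BZ} and constructions of solutions with such behaviour \cite{DZ,DN};
\item for the damped Klein-Gordon equation, resolution along a sequence of times \cite{Fei}, in the radial case \cite{BRS} and in one dimension \cite{CMY};
\item the analysis of subconformal blow-up in backward similarity variables \cite{MZ,Zaag}.
\end{itemize}

Our aim is to determine the asymptotic behaviour of \emph{all} global solutions of \eqref{EPDT}, as $t\to\infty$ and not only along a sequence. To our knowledge, the result is new even for $\Box u=|u|^p$.

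\paragraph{Notations} We put $\phi_\ell(t)\doteq t^{\ell+1}/(\ell+1)$ and $[x]_+\doteq\max\{x,0\}$. The ball of radius $R$ centred at $0\in\R^n$ is $B_R$. We write $f\lesssim g$ for $f\leqslant Cg$, and $f\approx g$ for $f\lesssim g\lesssim f$. Constants may depend on the solution under consideration.

\subsection{Main results}

\begin{definition}\label{def}
Let $(u_0,u_1)\in H^1(\R^n)\times L^2(\R^n)$ be supported in $B_R$. An \emph{energy solution} on $[1,T)$ is a distributional solution of \eqref{EPDT} such that
\[
u\in\mathcal C([1,T),H^1)\cap\mathcal C^1([1,T),L^2)\cap L^p_{\mathrm{loc}}([1,T),L^{2p}),\qquad \operatorname{supp}u(t,\cdot)\subset B_{R+\phi_\ell(t)-\phi_\ell(1)}.
\]
It is \emph{global} if $T=\infty$.
\end{definition}

We assume from now on that
\begin{equation}\label{range}
\frac{2}{p-1}<\alpha_*,\qquad (n-2)p<n+2,
\end{equation}
and that one of the following conditions holds:
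\[
\text{(A)}\quad(\mu+\ell)(p-1)+4\ell>0;\qquad\qquad\text{(B)}\quad \ell=\mu=\nu=0.
\]
Condition (A) is automatic when $\ell\geqslant0$ and $\ell+\mu>0$.

\begin{theorem}\label{main}
Assume \eqref{range} and either (A) or (B). Every global energy solution $u$ of \eqref{EPDT} has exactly one of the following two properties.
\begin{enumerate}
\item[(i)] For every $\alpha<\alpha_*$ we have $\|u(t,\phi_\ell(t)\,\cdot)\|_{L^2(\R^n)}=O(t^{-\alpha})$ as $t\to\infty$.
\item[(ii)] There is a function $U$, smooth in $B_1$ and zero outside, with
\[
U(y)\approx(1-|y|^2)^{\frac1{\ell+1}\left(\alpha_1-\frac2{p-1}\right)}\quad\text{in }B_1,
\]
such that $t^{-\frac2{p-1}}U(x/\phi_\ell(t))$ solves the equation in \eqref{EPDT} for $|x|<\phi_\ell(t)$, and
\[
\lim_{t\to\infty}\big\|t^{\frac2{p-1}}u(t,\phi_\ell(t)\,\cdot)-U\big\|_{L^2(\R^n)}=0.
\]
\end{enumerate}
\end{theorem}

In fact, we prove convergence in the energy norm on hyperboloids (Proposition \ref{conv}). The second alternative does occur.

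\begin{theorem}\label{exist}
Assume \eqref{range}, either (A) or (B), and $n\leqslant6$. There are compactly supported data in $H^1\times L^2$ for which \eqref{EPDT} has a global energy solution with property (ii).
\end{theorem}

\begin{remark}
The first condition in \eqref{range} says that $\alpha_*>0$ and that $p$ exceeds both $p_{\mathrm{Fuj}}$ and the conformal exponent $p_{\mathrm{conf}}\doteq1+2/\alpha_1$. If $\sqrt\delta\geqslant n(\ell+1)$, then $\alpha_*=\alpha_2$. In that case \eqref{range} contains every energy-subcritical power above the blow-up range of \cite{Pal,LPT}. In general, the interval $p_{\mathrm{Str}}<p\leqslant p_{\mathrm{conf}}$ is not covered.
\end{remark}

\begin{remark}
In case (B), \eqref{range} reads $\frac{n+3}{n-1}<p<\frac{n+2}{n-2}$, with no upper bound if $n=2$. The profile $U$ comes from a positive solution $Q\in H^1(\Hn)$ of $-\Delta_{\Hn}Q-\lambda Q=Q^p$ with $\lambda<\frac{(n-1)^2}4$. For $n\geqslant3$, Mancini and Sandeep \cite{MS} proved that this solution is unique up to isometries of $\Hn$, and radial about some point. Hence the limit in (ii) is a Lorentz transform of \emph{one} radial self-similar solution, which depends only on $n$ and $p$. Our proofs do not use this uniqueness.
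\end{remark}

\begin{remark}\label{local}
Let $n\leqslant6$ and $\frac1q\doteq[\frac n2(1-\frac1p)-1]_+$. By \eqref{range}, $q>\max\{2,p\}$. The Strichartz estimates (or Sobolev's inequality, if $q=\infty$) control the $L^q_tL^{2p}_x$ norm of a wave, locally in time, by its data in $H^1\times L^2$ and its source in $L^1_tL^2_x$. The usual contraction argument then gives a unique maximal energy solution, whose norm is unbounded if its lifespan is finite. So for $n\leqslant6$ we obtain a trichotomy for all data: blow-up, (i) or (ii). In any dimension, Theorem \ref{main} applies to global classical solutions.
\end{remark}

In Section \ref{S2} we turn \eqref{EPDT} into a damped equation on $\Hn$; for this use of hyperboloids see Tataru \cite{Tat}. In Section \ref{S3} we show that its global solutions are bounded. This combines the concavity method \cite{Lev,Caz} with a corrected Lyapunov functional in the spirit of \cite{HZ}. Section \ref{S4} studies the stationary solutions, and Section \ref{S5} contains the key gradient inequality. The theorems are proved in Section \ref{S6}.

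The use of gradient inequalities to prove convergence goes back to \cite{Loj,Sim}; see \cite{HJ} for damped waves, \cite{Chi} for the finite-dimensional reduction and \cite{FS} for non-analytic powers. In case (B) there is no compactness, and a solution could a priori split into several profiles moving apart. That profiles of equal sign attract each other is a familiar fact \cite{BC,CDE,CMY}. Here we build it into the gradient inequality, which frees us from any need for uniqueness or nondegeneracy of the profiles.

\section{Preliminary results}\label{S2}

\subsection{The stationary energy on hyperbolic space}

We set
\[
\kappa\doteq\frac{(\mu+\ell)(p-1)+4\ell}{2(\ell+1)},\quad\theta\doteq\frac{\sqrt\delta}{2(\ell+1)},\quad a\doteq\frac{2-\kappa}{p-1},\quad\gamma\doteq n-1-2a,\quad\sigma\doteq a+\gamma.
\]
Thus $\kappa>0$ in case (A), while $\kappa=0$ and $\theta=\frac12$ in case (B). A direct computation gives
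\begin{equation}\label{omega}
\frac\gamma2=\frac{1}{\ell+1}\Big(\alpha_1-\frac2{p-1}\Big),\qquad\omega_*\doteq\frac\gamma2-\Big[\theta-\frac n2\Big]_+=\frac1{\ell+1}\Big(\alpha_*-\frac2{p-1}\Big).
\end{equation}
Hence \eqref{range} implies $0<\omega_*\leqslant\gamma/2$.

We identify $\Hn$ with $B_1$ by the Klein model, so that the distance $\rho$ from $y$ to the origin satisfies $|y|=\tanh\rho$. For $b\in\R$ let $\psi_b\doteq(\cosh\rho)^{-b}=(1-|y|^2)^{b/2}$. We denote by $\|\cdot\|_q$ the norm of $L^q(\Hn)$ and by $\langle\cdot,\cdot\rangle$ the product of $L^2(\Hn)$. Integrals without a differential are taken over $\Hn$. Let
\[
\cH\doteq-\Delta_{\Hn}-a\sigma+(\tfrac14-\theta^2)\psi_2,\qquad f(v)\doteq\psi_\kappa|v|^p.
\]
On radial functions $\Delta_{\Hn}=\partial_\rho^2+(n-1)\coth\rho\,\partial_\rho$. Since $a+\sigma=n-1$, we find
\begin{equation}\label{barrier}
\cH\psi_b=\Big[(b-a)(\sigma-b)+\big((b+\tfrac12)^2-\theta^2\big)\psi_2\Big]\psi_b.
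\end{equation}
For $b=\frac{n-1}2+[\theta-\frac n2]_+$ the bracket is at least $\omega_*(\gamma-\omega_*)$. Writing $v=\psi_b\tilde v$ and integrating by parts, we conclude that
\begin{equation}\label{coercive}
\langle\cH v,v\rangle\geqslant\omega_*(\gamma-\omega_*)\|v\|_2^2 .
\end{equation}
Therefore $(v,\tilde v)\doteq\langle\cH v,\tilde v\rangle$ is a scalar product on $V\doteq H^1(\Hn)$, and its norm $\|\cdot\|$ is equivalent to the usual one. As $p$ is energy-subcritical, there is $\vartheta\in(0,1)$ with
\begin{equation}\label{GN}
\|v\|_{p+1}\lesssim\|v\|_2^{1-\vartheta}\|v\|^\vartheta .
\end{equation}
The inverse $G\doteq\cH^{-1}$ is bounded from $L^2$ and from $L^{(p+1)/p}$ to $V$. It preserves positivity, as one sees by testing with the negative part.

The functional
\[
\cI(v)\doteq\frac12\|v\|^2-\frac1{p+1}\int f(v)v
\]
is of class $\mathcal C^2$ on $V$. Its gradient and Hessian are
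\[
\cI'(v)=v-Gf(v),\qquad\cI''(v)\varphi=\varphi-G(f'(v)\varphi).
\]
On bounded sets, $\cI''$ is bounded and uniformly continuous. In case (B), all these objects are invariant under the isometries of $\Hn$.

\subsection{Similarity variables}

Let $u$ be a global energy solution. Put $\tau\doteq\phi_\ell(t)$ and $w\doteq C\tau^{\frac{\mu+\ell}{2(\ell+1)}}u$. For a suitable $C>0$, the equation becomes
\begin{equation}\label{weq}
\partial_\tau^2w-\Delta w+(\tfrac14-\theta^2)\tau^{-2}w=\tau^{-\kappa}|w|^p .
\end{equation}
Moreover, $\tau^aw=C_*t^{\frac2{p-1}}u$ with a constant $C_*>0$.

Fix $\tau_*\geqslant0$ such that $d_0\doteq\tau_*+\phi_\ell(1)-R>0$, and write $T\doteq\tau+\tau_*$. Then $T-|x|\geqslant d_0$ on the support of $w$. In the cone $|x|<T$ we use the variables $(s,y)\in\R\times\Hn$ and the unknown $z$ given by
\begin{equation}\label{z}
e^{2s}=T^2-|x|^2,\qquad y=\frac xT,\qquad z(s,y)\doteq e^{as}\Big(\frac T\tau\Big)^{\frac\kappa{p-1}}w(\tau,x).
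\end{equation}
Thus $T=e^s\cosh\rho$ and $T-|x|=e^{s-\rho}$, so $z(s,\cdot)$ is supported in $\{\rho\leqslant s-\ln d_0\}$. We fix $s_0$ with $e^{s_0}>2\tau_*+\phi_\ell(1)$. Then $z$ is defined for all $s\geqslant s_0$. Finally, let
\[
X^2\doteq\|z\|^2+\|z_s\|_2^2,\qquad E\doteq\tfrac12\|z_s\|_2^2+\cI(z),\qquad J\doteq\langle z,z_s\rangle+\tfrac\gamma2\|z\|_2^2 .
\]

\begin{lemma}\label{reduction}
The function $z$ belongs to $\mathcal C([s_0,\infty),V)\cap\mathcal C^1([s_0,\infty),L^2)$ and solves
\begin{equation}\label{zeq}
z_{ss}+\gamma z_s+\cH z=f(z)+\cR,\qquad\|\cR(s)\|_2\lesssim e^{-s}X(s).
\end{equation}
Here $\cR$ is continuous with values in $L^2$, and $\cR=0$ if $\tau_*=0$. Moreover,
\begin{align}
E'&=-\gamma\|z_s\|_2^2+\langle\cR,z_s\rangle,\label{energy}\\
J'&=2\|z_s\|_2^2+\tfrac{p-1}2X^2-(p+1)E+\langle\cR,z\rangle.\label{virial}
\end{align}
\end{lemma}

\begin{proof}
We have $\partial_\tau^2-\Delta=e^{-2s}(\partial_s^2+(n-1)\partial_s-\Delta_{\Hn})$. Let $k\doteq\tau/T=1-\tau_*e^{-s}\psi_1\geqslant\frac12$. Since $a(p-1)=2-\kappa$, the function $v=e^{as}w$ solves
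\[
v_{ss}+\gamma v_s-\Delta_{\Hn}v-a\sigma v+(\tfrac14-\theta^2)k^{-2}\psi_2v=k^{-\kappa}f(v).
\]
The substitution $v=k^{\kappa/(p-1)}z$ removes the factor $k^{-\kappa}$. The function $k-1$ and its derivatives of order at most two are $O(e^{-s})$. Hence $\cR$ is a linear combination of $z,z_s,\nabla z$ with smooth coefficients of size $O(e^{-s})$.

Now restrict $s$ to a compact interval. The corresponding hyperboloids meet the support of $w$ in a compact set, on which they are uniformly spacelike. By Definition \ref{def}, $F\doteq\Box w\in L^1_{\tau,\mathrm{loc}}L^2_x$. Let $w^\epsilon$ and $F^\epsilon$ be the mollifications of $w$ and $F$ in $x$. We apply the energy inequality to $w^\epsilon-w^{\epsilon'}$, between the initial hyperplane and a hyperboloid. It shows that the corresponding functions $z^\epsilon$ converge in $\mathcal C_sV\cap\mathcal C^1_sL^2$. This proves the regularity of $z$.

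Both $F^\epsilon\partial w^\epsilon\to F\partial w$ and $|w^\epsilon|^p\partial w^\epsilon\to|w|^p\partial w$ hold in $L^1_{\mathrm{loc}}$. So the integrated energy identity for $z^\epsilon$ passes to the limit and gives \eqref{energy}. To get \eqref{virial}, test \eqref{zeq} with $z$ and use $\int f(z)z=\frac{p+1}2X^2-(p+1)E$.
\end{proof}

In Sections \ref{S3} and \ref{S61} we use only the properties of $z$ listed in this lemma.

\section{Boundedness of global solutions}\label{S3}

\begin{lemma}\label{cont}
For every $M>0$ there are $K,\epsilon>0$ with the following property. If $X(s')\leqslant M$, and if $E(s)\leqslant M$ and $\|z(s)-z(s')\|_2\leqslant\epsilon$ for all $s\in[s',s'']$, then $X\leqslant K$ on $[s',s'']$.
\end{lemma}

\begin{proof}
By \eqref{GN}, on $[s',s'']$ we have
\[
X^2\leqslant2E+\tfrac2{p+1}\|z\|_{p+1}^{p+1}\leqslant C_M+C\epsilon^{(1-\vartheta)(p+1)}(X+M)^{\vartheta(p+1)}.
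\]
Choose $K>M$ with $K^2>C_M$. Then choose $\epsilon$ so small that this inequality excludes the value $X=K$. The claim follows from the continuity of $X$.
\end{proof}

\begin{proposition}\label{bounded}
The function $X$ is bounded, $\int_{s_0}^\infty\|z_s\|_2^2\dd s<\infty$, and $E(s)$ has a finite limit $E_\infty$.
\end{proposition}

\begin{proof}
Let $c_0\doteq\frac{p-1}8$. Fix $C_1$ with $|J|\leqslant C_1X^2$, and $\eta\in(0,1)$ with $\eta C_1\leqslant c_0$. Define
\[
\widetilde E\doteq E-e^{-\eta s}J,\qquad m(s)\doteq\exp\big(-\tfrac{p+1}\eta e^{-\eta s}\big),\qquad L\doteq\widetilde E/m .
\]
Choose $s_1$ large. For $s\geqslant s_1$ we have $2+c_0\leqslant(p+1)m\leqslant p+1$, and \eqref{virial} gives
\begin{equation}\label{J1}
J'\geqslant2\|z_s\|_2^2+3c_0X^2-(p+1)\widetilde E .
\end{equation}
Together with \eqref{energy}, this yields
\[
\widetilde E'\leqslant-\gamma\|z_s\|_2^2+(Ce^{-s}-2c_0e^{-\eta s})X^2+(p+1)e^{-\eta s}\widetilde E .
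\]
After increasing $s_1$, the middle term is nonpositive. Since $m'/m=(p+1)e^{-\eta s}$, we obtain
\begin{equation}\label{L}
L'\leqslant-\gamma\|z_s\|_2^2\qquad\text{for }s\geqslant s_1 .
\end{equation}
Put $M_0\doteq(p+1)|L(s_1)|$. Inserting $\widetilde E=mL$ and \eqref{L} in \eqref{J1}, we get
\begin{equation}\label{J2}
J'\geqslant(2+c_0)\Big(\|z_s\|_2^2+\gamma\int_{s_1}^s\|z_s\|_2^2\dd s'\Big)+2c_0X^2-M_0 .
\end{equation}

We claim that $J$ is bounded. Wherever $|J|>C_1M_0/c_0$ we have $c_0X^2>M_0$, and hence $J'\geqslant c_0|J|/C_1>0$. So $J$ is bounded from below. If $J$ ever exceeded $C_1M_0/c_0$, it would stay above this value and tend to $+\infty$. Suppose that this happens, and let
\[
\Phi\doteq\|z\|_2^2+\gamma\int_{s_1}^s\|z\|_2^2\dd s'.
\]
Then $\Phi'=2J\to\infty$ and
\[
\Phi'-\gamma\|z(s_1)\|_2^2=2\langle z,z_s\rangle+2\gamma\int_{s_1}^s\langle z,z_s\rangle\dd s'.
\]
By the Cauchy-Schwarz inequality and \eqref{J2}, for large $s$,
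\[
\Phi\Phi''\geqslant(1+\tfrac{c_0}2)\big(\Phi'-\gamma\|z(s_1)\|_2^2\big)^2\geqslant(1+\tfrac{c_0}4)(\Phi')^2 .
\]
Thus $\Phi^{-c_0/4}$ is positive, concave and strictly decreasing on a half-line, which is impossible. This proves the claim.

If $L$ took a negative value, \eqref{J1} and \eqref{L} would bound $J'$ from below by a positive constant from then on. Hence $L\geqslant0$. It follows that $L$ converges, that $\int^\infty\|z_s\|_2^2\dd s<\infty$, and that $E=mL+e^{-\eta s}J$ converges.

Integrating \eqref{J2} gives $\int_j^{j+1}X^2\dd s\lesssim1$. So there is $M\geqslant\sup E$ such that, for every large integer $j$, some $s_j\in[j,j+1]$ has $X(s_j)\leqslant M$. On $[s_j,s_j+2]$,
\[
\|z(s)-z(s_j)\|_2^2\leqslant2\int_j^\infty\|z_s\|_2^2\dd s'\to0\qquad\text{as }j\to\infty .
\]
Lemma \ref{cont} now shows that $X$ is bounded.
\end{proof}

\section{Finite-dimensional reduction near a self-similar profile}\label{S4}

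Let $Q\in V$ be a nonzero critical point of $\cI$. Then $\|Q\|^2\lesssim\|Q\|^{p+1}$, so $\|Q\|$ is bounded below by a positive constant independent of $Q$. Subcritical elliptic regularity on unit balls shows that $Q$ is continuous and tends to $0$ at infinity. Since $Q=Gf(Q)\geqslant0$, the strong maximum principle gives $Q>0$, and then $Q$ is smooth.

The operator $K_Q\varphi\doteq G(f'(Q)\varphi)$ is compact and self-adjoint on $V$. Let $A\doteq\mathrm{Id}-K_Q=\cI''(Q)$. Its kernel $N$ has finite dimension, and we denote by $\Pi$ the orthogonal projection onto $N$. We also use the Banach space
\[
Y\doteq\{\varphi\in V:\varphi/Q\in L^\infty\},\qquad\|\varphi\|_Y\doteq\|\varphi\|+\|\varphi/Q\|_\infty .
\]

\begin{lemma}\label{decay}
We have $Q\approx\psi_\sigma$. If $\varphi\in V$ and $A\varphi\in Y$, then $\varphi\in Y$.
\end{lemma}

\begin{proof}
Let $q$ be a function that tends to $0$ at infinity. By \eqref{coercive}, $\cH-q$ is coercive on $H^1_0(\{\rho>\rho_0\})$ for large $\rho_0$. So it obeys the comparison principle in that region, for functions in $V$. Note that $\psi_b\in V$ when $b>\frac{n-1}2$.

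Take $q=\psi_\kappa Q^{p-1}$, so that $(\cH-q)Q=0$, and fix $b\in(\frac{n-1}2,\sigma)$. By \eqref{barrier}, $\psi_b$ is a supersolution for large $\rho$. Hence $Q\lesssim\psi_b$ and $q\lesssim\psi_{b(p-1)}$.

Now fix $0<\epsilon<\min\{2,b(p-1)\}$. For $\tilde q\in\{q,pq\}$, formula \eqref{barrier} gives
\[
(\cH-\tilde q)(\psi_\sigma\mp\psi_{\sigma+\epsilon})=\pm\big(\epsilon(\gamma+\epsilon)+o(1)\big)\psi_{\sigma+\epsilon}\qquad\text{as }\rho\to\infty .
\]
Comparing $Q$ with multiples of these two functions, we get $Q\approx\psi_\sigma$.

If $A\varphi\in Y$, then $\tilde\varphi\doteq\varphi-A\varphi=K_Q\varphi$ satisfies
\[
(\cH-pq)\tilde\varphi=pqA\varphi=O(\psi_{\sigma+\epsilon}).
\]
In particular, $\tilde\varphi$ is continuous. Comparing $\pm\tilde\varphi$ with a large multiple of $\psi_\sigma-\psi_{\sigma+\epsilon}$ gives $|\tilde\varphi|\lesssim Q$.
\end{proof}

\begin{lemma}\label{LS}
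We have $N\subset Y$. There are a closed ball $B\subset N$ centred at $0$, an analytic map $\Psi:B\to Y$ and an exponent $\beta\in(1,2]$ such that $\Psi(0)=Q$ and, for all $\xi\in B$,
\begin{gather}
\Pi(\Psi(\xi)-Q)=\xi,\qquad\cI'(\Psi(\xi))\in N,\qquad\tfrac12Q\leqslant\Psi(\xi)\leqslant2Q,\label{Psi}\\
|\cI(\Psi(\xi))-\cI(Q)|\lesssim\|\cI'(\Psi(\xi))\|^\beta .\label{Loj}
\end{gather}
\end{lemma}

\begin{proof}
Lemma \ref{decay} shows that $N\subset Y$. Since $G$ preserves positivity and $Gf(Q)=Q$, the linear map $h\mapsto G(f(Q)h)$ is bounded from $L^\infty$ to $Y$. Therefore
\[
\cI'(Q+\varphi)=\varphi-G\big(f(Q)[(1+\varphi/Q)^p-1]\big)
\]
is an analytic map from the open unit ball of $Y$ to $Y$. Likewise, $\cI(Q+\varphi)$ is analytic there.

The map $\varphi\mapsto(\mathrm{Id}-\Pi)\cI'(Q+\varphi)+\Pi\varphi$ has derivative $A+\Pi$ at $0$. This operator is bijective on $V$, and by Lemma \ref{decay} it is bijective on $Y$. By the analytic inverse function theorem, the map has an analytic local inverse in $Y$. We define $\Psi-Q$ as the restriction of this inverse to a small ball of $N$. This gives \eqref{Psi}.

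The function $e(\xi)\doteq\cI(\Psi(\xi))$ is analytic. By \eqref{Psi}, its gradient is $\cI'(\Psi(\xi))$. \L ojasiewicz's theorem \cite{Loj} states that a real analytic function on a finite-dimensional space satisfies $|e(\xi)-e(0)|\lesssim|\nabla e(\xi)|^\beta$ near $0$, for some $\beta\in(1,2]$. After shrinking $B$, this is \eqref{Loj}.
\end{proof}

\section{A one-sided \L ojasiewicz inequality}\label{S5}

In this section $(v_j)$ is a bounded sequence in $V$ such that
\begin{equation}\label{PS}
\varepsilon_j\doteq\|\cI'(v_j)\|\to0,\qquad\cI(v_j)\to E_\infty .
\end{equation}
An isometry of $\Hn$ acts on functions by composition with its inverse. We call two sequences of isometries \emph{divergent} if the distance between the images of the origin tends to infinity. The next lemma is of a standard type; compare \cite{BS}.

\begin{lemma}\label{profiles}
Along a subsequence, $v_j=\sum_{i=1}^kg_{i,j}Q_i+o(1)$ in $V$. Here $k\geqslant0$, the $Q_i$ are positive critical points of $\cI$, and the sequences of isometries $(g_{i,j})_j$ are pairwise divergent. In case (A), $k\leqslant1$ and the isometry is the identity. In both cases $E_\infty=\sum_i\cI(Q_i)$.
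\end{lemma}

\begin{proof}
By Rellich's theorem, every weak limit of $(v_j)$ is a critical point. In case (A), $\psi_\kappa$ tends to $0$ at infinity. So $v_j\rightharpoonup Q$ implies $f(v_j)\to f(Q)$ in $L^{(p+1)/p}$, and $v_j=\cI'(v_j)+Gf(v_j)\to Q$ in $V$.

In case (B), suppose that $k\geqslant0$ pairwise divergent sequences with $g_{i,j}^{-1}v_j\rightharpoonup Q_i\neq0$ have been found. Put $r_j\doteq v_j-\sum_ig_{i,j}Q_i$. A covering of $\Hn$ by unit balls $B$ with bounded overlap gives
\[
\|r_j\|_{p+1}^{p+1}\lesssim\|r_j\|^2\sup_B\|r_j\|_{L^{p+1}(B)}^{p-1}.
\]
So, unless $r_j\to0$ in $L^{p+1}$, there are isometries with $g_{k+1,j}^{-1}r_j\rightharpoonup Q_{k+1}\neq0$ along a subsequence. They diverge from the previous ones, because $g_{i,j}^{-1}r_j\rightharpoonup0$ for $i\leqslant k$. Hence $Q_{k+1}$ is also the weak limit of $g_{k+1,j}^{-1}v_j$, and it is a critical point.

We have $\|v_j\|^2=\sum_i\|Q_i\|^2+\|r_j\|^2+o(1)$, and the norms $\|Q_i\|$ are bounded below. So the procedure stops after finitely many steps, with $r_j\to0$ in $L^{p+1}$. Then
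\[
r_j=\cI'(v_j)+G\Big(f(v_j)-\sum_if(g_{i,j}Q_i)\Big)\to0\quad\text{in }V .
\]
The formula for $E_\infty$ follows from the divergence of the isometries.
\end{proof}

\begin{proposition}\label{key}
There is $\beta\in(1,2]$ such that $\cI(v_j)-E_\infty\leqslant\varepsilon_j^\beta$ for all large $j$.
\end{proposition}

\begin{proof}
If not, there is a subsequence with $\cI(v_{j_m})-E_\infty>\varepsilon_{j_m}^{1+1/m}$. It therefore suffices to show that, along any subsequence as in Lemma \ref{profiles},
\begin{equation}\label{goal}
\cI(v_j)-E_\infty\lesssim\varepsilon_j^\beta\qquad\text{for some }\beta>1\text{ and all large }j.
\end{equation}
We drop the index $j$; limits refer to $j\to\infty$. Let $K_i,A_i,N_i,\Pi_i,\Psi_i$ be the objects of Section \ref{S4} attached to $Q_i$. Let $\beta$ be the smallest of the exponents in \eqref{Loj}, with $\beta=2$ if $k=0$. Recall that $k\geqslant2$ can occur only in case (B), where $f(v)=|v|^p$.

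\emph{Step 1: decomposition.} We look for $\xi_i\in N_i$ such that, with
\[
P_i\doteq g_i\Psi_i(\xi_i),\qquad S\doteq\sum_iP_i,\qquad r\doteq v-S,
\]
we have $r\perp g_iN_i$ for every $i$. By \eqref{Psi} and divergence, $\Pi_ig_i^{-1}r=-\xi_i+o(1)$. The error is continuous in $(\xi_1,\dots,\xi_k)$ and tends to $0$ uniformly on the product of the balls. Brouwer's theorem provides a solution with $\xi_i\to0$. Consequently $r\to0$. We put
\[
\zeta_i\doteq\cI'(P_i)\in g_iN_i,\qquad Z\doteq\sum_i\|\zeta_i\|,\qquad\Theta\doteq\sum_{i\neq l}\int P_i^pP_l,\qquad h\doteq S^p-\sum_iP_i^p .
\]
Then $Z\to0$ and $\Theta\to0$, and $\Theta$ and $h$ vanish if $k\leqslant1$. Moreover,
\begin{equation}\label{gradS}
\cI'(S)=\sum_i\zeta_i-Gh .
\end{equation}
We have $0\leqslant h\leqslant S^p$. At a point where $P_i$ is the largest term, $h\leqslant S^p-P_i^p\lesssim P_i^{p-1}\sum_{l\neq i}P_l$. Therefore
\begin{equation}\label{h}
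\int h^{\frac{p+1}p}\leqslant\int hS\lesssim\Theta,\qquad\|Gh\|\lesssim\Theta^{\frac p{p+1}} .
\end{equation}

\emph{Step 2: the remainder.} We claim that, for large $j$, all $\tilde r\perp\sum_ig_iN_i$ and all $\eta_i\in N_i$,
\begin{equation}\label{inv}
\|\tilde r\|\lesssim\Big\|\cI''(S)\tilde r+\sum_ig_i\eta_i\Big\| .
\end{equation}
Otherwise, along a subsequence, $\|\tilde r\|=1$ and the right-hand side tends to $0$. The spaces $g_iN_i$ are asymptotically orthogonal, so the $\eta_i$ are bounded. We may assume that $\eta_i\to\eta_i^*$ and $g_i^{-1}\tilde r\rightharpoonup r_i\perp N_i$.

Now $f'(S)-\sum_ig_if'(Q_i)\to0$ in $L^{\frac{p+1}{p-1}}$, so $\cI''(S)=\mathrm{Id}-\sum_ig_iK_ig_i^{-1}+o(1)$ in operator norm. As $K_i$ is compact,
\[
\tilde r=\sum_ig_i(K_ir_i-\eta_i^*)+o(1)\quad\text{in }V .
\]
Applying $g_i^{-1}$ and taking weak limits gives $A_ir_i=-\eta_i^*\in N_i$. Since $A_i$ is self-adjoint, $\eta_i^*=0$, and then $r_i=0$. Thus $\tilde r\to0$, a contradiction.

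By \eqref{gradS}, $\cI'(v)=\sum_i\zeta_i-Gh+\cI''(S)r+o(\|r\|)$. Hence \eqref{h} and \eqref{inv} imply
\begin{equation}\label{r}
\|r\|\lesssim\varepsilon+\Theta^{\frac p{p+1}},\qquad\text{and so}\qquad\|r\|^2\leqslant C\varepsilon^2+o(\Theta).
\end{equation}

\emph{Step 3: the kernel components.} If $\zeta_i\neq0$, let
\[
\chi_i\doteq g_i\,D\Psi_i(\xi_i)\big[g_i^{-1}\zeta_i/\|\zeta_i\|\big].
\]
Since $\Psi_i$ is analytic with values in the space $Y$ attached to $Q_i$, we have $\|\chi_i\|\lesssim1$ and $|\chi_i|\lesssim P_i$. Differentiating the first two relations in \eqref{Psi} shows that $(\zeta_i,\chi_i)=\|\zeta_i\|$ and $\cI''(P_i)\chi_i\in g_iN_i$. The latter gives $(r,\chi_i)=\int f'(P_i)r\chi_i$. For $l\neq i$, divergence gives $(\zeta_l,\chi_i)=o(Z)$. Using \eqref{gradS}, we find
\begin{align*}
(\cI'(v),\chi_i)={}&\|\zeta_i\|+o(Z)-\int h\chi_i-\int\big(f'(S)-f'(P_i)\big)r\chi_i\\
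&-\int\big(f(S+r)-f(S)-f'(S)r\big)\chi_i .
\end{align*}
The first integral is $O(\Theta)$ by \eqref{h}. The second is $O(\Theta^{p/(p+1)}\|r\|)$, because $0\leqslant(S^{p-1}-P_i^{p-1})P_i\leqslant h$. The third is $O(\|r\|^2)$, because
\[
|f(S+r)-f(S)-f'(S)r|\,S\lesssim S^{p-1}r^2+|r|^{p+1},
\]
as one checks separately for $|r|\leqslant S/2$ and $|r|>S/2$. Summing over $i$ and using \eqref{r}, we get
\begin{equation}\label{Z}
Z\lesssim\varepsilon+\Theta .
\end{equation}

\emph{Step 4: the energy.} For $i\neq l$ we have $(P_i,P_l)=\int P_i^pP_l+(\zeta_i,P_l)$. Since $\zeta_i\in g_iN_i$, we have $|\zeta_i|\lesssim\|\zeta_i\|P_i$ and
\[
(\zeta_i,P_l)=\int f'(g_iQ_i)\zeta_iP_l=O(Z\Theta)=o(\Theta).
\]
By convexity,
\[
S^{p+1}-\sum_iP_i^{p+1}=\sum_iP_i(S^p-P_i^p)\geqslant p\sum_{i\neq l}P_i^pP_l .
\]
Therefore
\[
\cI(S)\leqslant\sum_i\cI(P_i)+\Big(\frac12-\frac p{p+1}+o(1)\Big)\Theta .
\]
Next, $(\cI'(S),r)=-\int hr$ by \eqref{gradS} and the orthogonality of $r$. So Taylor's formula, \eqref{h} and \eqref{r} give $\cI(v)\leqslant\cI(S)+C\varepsilon^2+o(\Theta)$. Finally, by \eqref{Loj} and \eqref{Z},
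\[
\sum_i\cI(P_i)-E_\infty\leqslant CZ^\beta\leqslant C\varepsilon^\beta+o(\Theta).
\]
Adding these estimates, we arrive at
\[
\cI(v)-E_\infty\leqslant C\varepsilon^\beta-\Big(\frac{p-1}{2(p+1)}-o(1)\Big)\Theta,
\]
which proves \eqref{goal}.
\end{proof}

\section{Convergence to a single profile}\label{S6}

\subsection{Convergence on hyperboloids}\label{S61}

\begin{proposition}\label{conv}
There is a critical point $Q$ of $\cI$ such that $(z,z_s)\to(Q,0)$ in $V\times L^2$ as $s\to\infty$, and $\cI(Q)=E_\infty$. If $Q=0$, then $X(s)=O(e^{-\omega s})$ for every $\omega<\omega_*$.
\end{proposition}

\begin{proof}
Fix $\chi\in\mathcal C_0^\infty((0,1))$ with $\chi\geqslant0$ and $\int_0^1\chi\dd s=1$. For large integers $j$ let
\[
\chi_j\doteq\chi(\cdot-j),\qquad v_j\doteq\int\chi_jz\dd s,\qquad D_j^2\doteq\int_j^{j+1}\big(\|z_s\|_2^2+e^{-2s}\big)\dd s .
\]
By Proposition \ref{bounded}, $z$ and $v_j$ are bounded in $V$, and $\sum_jD_j^2<\infty$.

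\emph{Step 1: time averages.} On $[j,j+1]$ the function $\hat z\doteq z-v_j$ satisfies $\|\hat z\|_2\leqslant D_j$ and $\int\chi_j\hat z\dd s=0$. We test \eqref{zeq} with $\chi_j\hat z$ and integrate by parts in the term with $z_{ss}$. This gives
\[
\int\chi_j\|\hat z\|^2\dd s=\int\chi_j\langle f(z)-f(v_j),\hat z\rangle\dd s+O(D_j^2).
\]
By \eqref{GN}, $\langle f(z)-f(v_j),\hat z\rangle\leqslant C\|\hat z\|_{p+1}^2\leqslant\frac12\|\hat z\|^2+C\|\hat z\|_2^2$. Hence
\begin{equation}\label{osc}
\int\chi_j\|\hat z\|^2\dd s\lesssim D_j^2 .
\end{equation}
Averaging \eqref{zeq} against $\chi_j$, we obtain
\[
\cH v_j-f(v_j)=\int\Big[(\chi_j'-\gamma\chi_j)z_s+\chi_j\cR+\chi_j\big(f(z)-f(v_j)\big)\Big]\dd s .
\]
With \eqref{osc}, this yields the first of the estimates
\begin{equation}\label{avg}
\|\cI'(v_j)\|\lesssim D_j,\qquad\int\chi_jE\dd s=\cI(v_j)+O(D_j^2).
\end{equation}
The second follows from \eqref{osc} and Taylor's formula at $v_j$, whose linear term has average zero. In particular, $(v_j)$ satisfies \eqref{PS}.

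\emph{Step 2: finite length.} By \eqref{energy}, $E'\leqslant-\frac\gamma2\|z_s\|_2^2+Ce^{-2s}$. So for $s\in[j,j+1]$,
\[
\frac\gamma2\int_{j+1}^\infty\|z_s\|_2^2\dd s'\leqslant E(s)-E_\infty+Ce^{-2j}.
\]
We average this inequality against $\chi_j$ and apply \eqref{avg} and Proposition \ref{key}. For large $j$ we get
\[
\Sigma_j\doteq\sum_{i\geqslant j}D_i^2\lesssim D_j^\beta .
\]
By concavity,
\[
\Sigma_j^{1-1/\beta}-\Sigma_{j+1}^{1-1/\beta}\geqslant(1-\tfrac1\beta)\Sigma_j^{-1/\beta}D_j^2\gtrsim D_j .
\]
Hence $\sum_jD_j<\infty$, and $\int^\infty\|z_s\|_2\dd s<\infty$.

\emph{Step 3: strong convergence.} It follows that $z(s)$ converges in $L^2$ to some $Q$. It also converges weakly in $V$ and, by \eqref{GN}, strongly in $L^{p+1}$. Then $v_j=\cI'(v_j)+Gf(v_j)\to Gf(Q)$ in $V$. So $Q$ is a critical point and $\cI(Q)=E_\infty$. Finally,
\[
X^2=2E+\tfrac2{p+1}\int f(z)z\to\|Q\|^2 .
\]
Together with the weak convergence, this gives $(z,z_s)\to(Q,0)$ in $V\times L^2$.

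\emph{Step 4: the case $Q=0$.} Let $0<\omega<\omega_*$ and $\tilde z\doteq e^{\omega s}z$. Then
\[
\tilde z_{ss}+(\gamma-2\omega)\tilde z_s+\cH_\omega\tilde z=e^{-(p-1)\omega s}f(\tilde z)+e^{\omega s}\cR,\qquad\cH_\omega\doteq\cH-\omega(\gamma-\omega).
\]
Here $\gamma-2\omega>0$, and $\cH_\omega$ is coercive by \eqref{coercive}. Put
\[
\widetilde X^2\doteq\|\tilde z_s\|_2^2+\langle\cH_\omega\tilde z,\tilde z\rangle\approx e^{2\omega s}X^2,\qquad\mathcal P\doteq e^{-(p-1)\omega s}\int f(\tilde z)\tilde z .
\]
Since $X\to0$, we have $\mathcal P=O(X^{p-1}\widetilde X^2)=o(\widetilde X^2)$. Identities \eqref{energy} and \eqref{virial} become
\begin{align*}
\big(\tfrac12\widetilde X^2-\tfrac1{p+1}\mathcal P\big)'&=-(\gamma-2\omega)\|\tilde z_s\|_2^2+o(\widetilde X^2),\\
\langle\tilde z,\tilde z_s\rangle'&=\|\tilde z_s\|_2^2-(\gamma-2\omega)\langle\tilde z,\tilde z_s\rangle-\langle\cH_\omega\tilde z,\tilde z\rangle+o(\widetilde X^2).
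\end{align*}
For small $\epsilon>0$ and large $s$, the quantity $\frac12\widetilde X^2-\frac1{p+1}\mathcal P+\epsilon\langle\tilde z,\tilde z_s\rangle$ is therefore nonincreasing and comparable to $\widetilde X^2$. So $\widetilde X$ is bounded.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $Q$ be given by Proposition \ref{conv}. Define $U\doteq C_*^{-1}\psi_{-a}Q$ in $B_1$, and $U\doteq0$ outside. If $Q\neq0$, then $U\approx\psi_\gamma$ by Lemma \ref{decay}, which by \eqref{omega} is the bound in (ii). Reversing \eqref{z} with $\tau_*=0$ shows that $t^{-2/(p-1)}U(x/\phi_\ell(t))$ solves the equation inside the cone.

It remains to return to the slices of constant time. Fix a large $T=\tau+\tau_*$. The point $(\tau,Ty)$ has coordinates $(s(y),y)$, where $e^{s(y)}=T\psi_1(y)$, and
\[
T^aw(\tau,Ty)=(\tau/T)^{\frac\kappa{p-1}}\,\psi_{-a}(y)\,z(s(y),y).
\]
Where $s(y)<s_0$ we have $T-|x|\leqslant e^{2s_0}/T<d_0$, so $w$ vanishes there. The Lebesgue measure of this part of $B_1$ tends to $0$. On the remaining part we use
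\[
|z(s(y),y)-Q(y)|^2\lesssim\int_{s(y)}^{s(y)+1}\big(|z-Q|^2+|z_s|^2\big)(s,y)\dd s .
\]
The Lebesgue measure $\mathrm dy$ is $\psi_{n+1}$ times the hyperbolic volume. Also $\psi_{-a}^2\psi_{n+1}=\psi_{\gamma+2}\leqslant(e^s/T)^{\gamma+2}$ when $s\geqslant s(y)$. Hence
\[
\int_{s(y)\geqslant s_0}\psi_{-a}^2|z(s(y),y)-Q|^2\dd y\lesssim\int_{s_0}^{\ln T+1}\Big(\frac{e^s}T\Big)^{\gamma+2}\big(\|z-Q\|_2^2+\|z_s\|_2^2\big)\dd s .
\]
The right-hand side tends to $0$ as $T\to\infty$. If $Q=0$, it is $O(T^{-2\omega})$ for every $\omega<\omega_*$.

Now recall that $\tau^aw=C_*t^{2/(p-1)}u$, that $\tau/T\to1$, and that dilations are continuous on $L^2$. We obtain (ii) if $Q\neq0$. If $Q=0$, we obtain (i) by \eqref{omega}. The two properties exclude each other because $\frac2{p-1}<\alpha_*$. \qed

\subsection{Proof of Theorem \ref{exist}}

We take $\tau_*=0$ and solve \eqref{zeq}, with $\cR=0$, for smooth compactly supported data at $s=0$. On compact sets, the local-in-time Strichartz estimates hold for wave operators with smooth coefficients \cite{Kap}. So the argument of Remark \ref{local} gives a maximal solution in $\mathcal C_sV\cap\mathcal C_s^1L^2\cap L^p_{s,\mathrm{loc}}L^{2p}$. It depends continuously on the data, propagates at unit speed and satisfies \eqref{energy} and \eqref{virial}. It can be continued as long as $X$ stays bounded.

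\emph{Step 1: shooting.} Following \cite{PS}, let
\[
\mathcal N(v)\doteq\|v\|^2-\int f(v)v,\qquad d\doteq\inf\{\cI(v):v\neq0,\ \mathcal N(v)=0\}.
\]
By Sobolev's inequality, $\mathcal N>0$ in a punctured neighbourhood of $0$. Since $\cI(v)=\frac{p-1}{2(p+1)}\|v\|^2$ when $\mathcal N(v)=0$, we have $d>0$. The set $\{\cI<d\}$ is thus the disjoint union of the open sets
\[
O_+\doteq\{\cI<d,\ \mathcal N>0\}\cup\{0\},\qquad O_-\doteq\{\cI<d,\ \mathcal N<0\}.
\]
Let $\eta\in(0,1)$ be small. Choose a nonzero $v_*\in\mathcal C_0^\infty(\Hn)$ with $\mathcal N(v_*)=0$ and $\cI(v_*)<d+\eta$. For $\lambda\geqslant0$, consider the solution with data $(\lambda v_*,0)$. Its initial energy is
\[
\Big(\frac{\lambda^2}2-\frac{\lambda^{p+1}}{p+1}\Big)\|v_*\|^2<d+\eta .
\]
Let $\Lambda_\pm$ be the set of $\lambda$ for which, at some time, $E<d$ and $z\in O_\pm$. These sets are open in $[0,\infty)$. They are disjoint, because $E$ is nonincreasing and $z$ is continuous. Moreover, $0\in\Lambda_+$ and all large $\lambda$ lie in $\Lambda_-$. So some $\lambda$ belongs to neither set. For the corresponding solution, on its whole interval of existence,
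\[
d\leqslant E<d+\eta,\qquad\gamma\int\|z_s\|_2^2\dd s\leqslant\eta .
\]

\emph{Step 2: this solution is global.} Since $E(0)\geqslant0$, we have $\lambda^{p-1}\leqslant\frac{p+1}2$. Hence there is $M\geqslant d+1$, independent of $\eta$, such that
\[
X(0)\leqslant M,\qquad\tfrac{p-1}2M^2\geqslant(p+1)(d+1)+1 .
\]
Let $K$ be given by Lemma \ref{cont}, and suppose that $X(s')\leqslant M$. If $\eta$ is small enough, that lemma shows that the solution exists on $[s',s'+2]$, with $X\leqslant K$ there. We multiply \eqref{virial} by $\tilde\chi\doteq\chi(\cdot-s'-1)$ and integrate by parts:
\[
\frac{p-1}2\int\tilde\chi X^2\dd s\leqslant(p+1)(d+1)-\int(\tilde\chi'-\gamma\tilde\chi)\langle z,z_s\rangle\dd s\leqslant(p+1)(d+1)+CK\sqrt\eta .
\]
If $CK\sqrt\eta\leqslant1$, then $X(s'')\leqslant M$ for some $s''\in[s'+1,s'+2]$. By induction, $z$ is global. Its limit $Q$ in Proposition \ref{conv} has $\cI(Q)\geqslant d$, so $Q\neq0$.

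\emph{Step 3: return to the Cauchy problem.} For some $\rho_0$, the function $z$ is supported in $\{\rho\leqslant\rho_0+s\}$. Define $w$ by \eqref{z} for $s\geqslant0$, and set $w=0$ where $\tau-|x|<e^{-\rho_0}$. These definitions are compatible, and they give a solution of \eqref{weq} in a half-space $\{\tau\geqslant\tau_1\}$.

Locally, $\Box w\in L^1_sL^2_y$. On a bounded interval of $\tau$, Duhamel's formula in the variable $s$ writes $w$ as a free wave of finite energy plus an integral of free waves. Each of the latter vanishes on a hyperboloid and is cut off to its future, and their energy norms are integrable. By the energy identity and the Strichartz estimates in $\R^{1+n}$, each of these waves lies in $\mathcal C_\tau H^1\cap\mathcal C^1_\tau L^2\cap L^p_\tau L^{2p}$, with norm controlled by its energy norm. By Minkowski's inequality, $w$ lies in the same space.

Finally, the equation in \eqref{EPDT} is invariant under the scalings $u\mapsto b^{2/(p-1)}u(bt,b^{\ell+1}x)$, $b>0$, which translate $z$ in $s$. We choose $b$ with $\phi_\ell(b)=\tau_1$. This gives a global energy solution on $[1,\infty)$ with compactly supported data. Since $Q\neq0$, it has property (ii). \qed

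\section{Concluding remarks and open problems}

In the range \eqref{range}, a global solution of \eqref{EPDT} cannot decay at a rate strictly between $t^{-2/(p-1)}$ and $t^{-\alpha_*}$, in the norm of Theorem \ref{main}. Nor can it oscillate among several profiles or split into parts travelling with different velocities. The sign of $|u|^p$ enters only in Sections \ref{S4} and \ref{S5}. There it makes every profile positive, which yields both the analyticity of the reduced energy and the attraction between profiles. For $|u|^{p-1}u$ these two arguments are not available.

The main case left open is $p_{\mathrm{Str}}<p\leqslant p_{\mathrm{conf}}$. There $\gamma\leqslant0$, so the equation on $\Hn$ has no damping and our Lyapunov functional gives no control. We also do not treat parameters that satisfy neither (A) nor (B), such as $\ell=\mu=0<\nu^2$.

In case (A), we do not know whether the profile $U$ is unique. In both cases, it is natural to expect that the data with property (ii) form a hypersurface separating decay from blow-up. The proof of Theorem \ref{exist} is consistent with this picture, but does not establish it.

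\end{document}
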